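\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\Sc{\mathcal{R}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Curvature conditions that pass to Gromov--Hausdorff limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a convex positivity condition on curvature passes to smooth Gromov--Hausdorff limits of the same dimension if and only if it implies nonnegative Ricci curvature. More generally, under a lower Ricci bound every nonnegative convex curvature integral is lower semicontinuous. On a singular noncollapsed limit space, we prove that the limit of the scalar curvature is intrinsic on the regular set. It is not intrinsic at cone points, so Naber's conjectured energy identity fails.
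\end{abstract}
\maketitle

\section{Introduction}

Which pointwise curvature conditions survive when Riemannian manifolds converge, in the Gromov--Hausdorff sense, to a smooth manifold of the same dimension? Alexandrov geometry handles nonnegative sectional curvature \cite{BBI}, optimal transport handles nonnegative Ricci curvature \cite{Vi}, and Ricci flow handles the PIC1 condition \cite{LT1}. Under a lower bound on sectional curvature, Petrunin \cite{Pe} and Lebedeva--Petrunin \cite{LP} proved that the whole curvature tensor converges weakly.

Scalar curvature behaves differently. Lee and Topping \cite{LT2} showed that its nonnegativity can be lost even when the distance functions converge uniformly on a fixed sphere; see also \cite{KX}. It is retained under stronger kinds of convergence \cite{Gr,Ba,MY}.

In this paper we find the dividing line between these two behaviours. By a \emph{positivity condition} we mean a closed convex $O(n)$-invariant cone $\cC$ of algebraic curvature tensors on $\R^n$, other than the whole space, whose interior contains the curvature tensor of the round sphere.

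\begin{thm}\label{main}
Suppose $n\geq3$ and $\cC$ is a positivity condition. The following are equivalent.
\begin{enumerate}
\item Whenever closed Riemannian $n$-manifolds with $\Rm\in\cC$ converge in the Gromov--Hausdorff sense to a closed Riemannian $n$-manifold, the limit has $\Rm\in\cC$.
\item Every element of $\cC$ has nonnegative Ricci curvature.
\end{enumerate}
\end{thm}

For example, the pinching condition $\Ric\geq\delta\Sc g\geq0$ survives, where $\Sc$ denotes scalar curvature. Nonnegativity of the sum of the lowest $k$ eigenvalues of the curvature operator survives exactly when $k\leq n-1$.

That (1) implies (2) follows from a connected sum construction of a familiar kind, cf.\ Hoelzel \cite{Ho}. The substance is the converse, which we obtain by taking $F=\operatorname{dist}(\cdot,\cC)$ in the following.

\begin{thm}\label{lsc}
Suppose $n\geq 3$, and closed $n$-manifolds $(M_i,g_i)$ with a uniform lower Ricci bound converge in the Gromov--Hausdorff sense to a closed Riemannian $n$-manifold $(M,g)$. Then for every convex $O(n)$-invariant function $F\geq0$ on algebraic curvature tensors,
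$$\int_MF(\Rm_g)\,d\vol_g\leq\liminf_{i\to\infty}\int_{M_i}F(\Rm_{g_i})\,d\vol_{g_i}.$$
\end{thm}

The same method applies to singular limits. Naber's energy identity conjecture \cite[Conjecture 2.20]{Na} predicts that along a noncollapsed sequence with a lower Ricci bound, the measures $\Sc\,d\vol$ converge to a measure whose codimension two part is given by the angle defect of the limit space. We show that the limit space does determine the limit measure on its regular set, i.e.\ where the tangent cones are $\R^n$.

\begin{thm}\label{regular}
Suppose $n\geq3$, and complete pointed $n$-manifolds $(M_i,g_i,p_i)$ with $\Ric\geq-(n-1)$ and $\inf_i\vol B(p_i,1)>0$ converge to $(X,p)$. Then the measures $\Sc(g_i)\,d\vol_{g_i}$ have uniformly bounded total variation near each regular point of $X$. Every subsequential weak limit restricts on the regular set to one and the same measure $\Sc_X$, which depends only on $X$.

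In particular, if $X$ is a smooth manifold $(M,g)$ then $\Sc(g_i)\,d\vol_{g_i}\rightharpoonup\Sc(g)\,d\vol_g$.
\end{thm}

On the singular set, however, the conjecture is false.

\begin{thm}\label{cone}
Suppose $n\geq3$, $\Theta\in(0,1)$, and $X$ is the product of $\R^{n-2}$ with the flat cone of angle $2\pi\Theta$. There are two sequences of metrics on $\R^n$, uniformly equivalent to the Euclidean metric and with $\Ric\geq-1/i$, whose distances converge locally uniformly to that of $X$, and whose scalar curvature measures converge respectively to
$$4\pi(1-\Theta)\,\mathcal H^{n-2}\qquad\text{and}\qquad\frac{1+\Theta}{2\Theta}\cdot4\pi(1-\Theta)\,\mathcal H^{n-2},$$
restricted to the singular set of $X$.
\end{thm}

This cannot happen under a lower sectional curvature bound \cite{LP}. The example is elementary, and should be compared with the recent collapsed counterexamples to Yau's question on scalar curvature integrals \cite{HZ,Xu,Ch}. For an approach to scalar curvature measures by Ricci flow, see \cite{Lo}.

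To prove Theorems \ref{lsc} and \ref{regular}, we compare the curvature with its linearisation in harmonic coordinates, which does pass to the limit. The difficulty is that the approximating manifolds can be almost polyhedral. Their curvature then sits on thin ridges of codimension two, where the coordinates degenerate. In Section \ref{two_sect} we show that only two directions degenerate, apart from a small fraction of the curvature. In Section \ref{GB_sect} we recover the curvature of the ridges from the Gauss--Bonnet formula on the level surfaces of the other $n-2$ coordinates.

We rely on the transformation theorem of Cheeger--Jiang--Naber \cite{CJN}, and Section \ref{two_sect} adapts their ideas of sharp cone splitting and nondegeneration to ridges of arbitrarily small angle. Curvature is estimated through level sets in \cite{Pe,LP,St}. Along the way we need a local $L^1$ bound for scalar curvature; in the K\"ahler case such bounds are due to Liu--Sz\'ekelyhidi \cite{LS} and Jiang--Liu \cite{JL}.

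The examples behind Theorem \ref{main} have unbounded topology, so the dividing line could move in the setting of \cite{LT2}.

\begin{question}
Is nonnegative isotropic curvature inherited by a smooth metric whose distance is a uniform limit of distances of such metrics on the same manifold?
\end{question}

\section{The building block}

Throughout, $M$ is complete of dimension $n\geq3$, and $\Ric\geq-\kappa$ with $\kappa>0$. Constants $C,c>0$, and those implicit in $\lesssim$, depend only on $n$ unless we say otherwise. We write $\Psi$ for any quantity that tends to zero with $\e$ when the other parameters are fixed. We write $tB$ for the concentric dilate of a ball $B$, and $\lambda(A)$ for the least eigenvalue of a symmetric matrix $A$. We set $L=2^{10}$.

For a harmonic map $u$ into $\R^n$, and a harmonic function or map $f$, define
$$A=\big(\langle\nabla u^j,\nabla u^k\rangle\big),\qquad b=\Delta A+4\kappa A,\qquad b_f=\Delta|\nabla f|^2+4\kappa|\nabla f|^2.$$
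The Bochner formula reads $b_f=2|\nabla^2f|^2+2(\Ric+2\kappa g)(\nabla f,\nabla f)$, so $b\geq2\kappa A\geq0$.

Let $A_B$ be the average of $A$ over $B=B(x,r)$. If $A_B$ is invertible, let $S$ be the lower triangular matrix with positive diagonal such that $SA_BS^t=I$. To \emph{normalise at $B$} is to replace $g$, $\kappa$, $u$ by $r^{-2}g$, $r^2\kappa$, $r^{-1}S(u-u(x))$. After normalising we write $H=A-I$. Set
$$a(B)=\fint_B|SAS^t-I|+r\sqrt\kappa,\qquad m(B)=\int_B\tr(A_B^{-1}b),\qquad\theta(B)=r^{2-n}m(B),$$
using the Hilbert--Schmidt norm. We also write $a(x,r)$, and so on. These quantities are unchanged by invertible linear changes of $u$, and $a$ and $\theta$ are scale invariant.

We call $u$ an \emph{$\e$-chart} on a ball $\Omega$ if, for every ball $B=B(x,r)\subset\Omega$, the matrix $A_B$ is invertible, $a(B)\leq\e$, $\vol B\geq(1-\e)\omega_nr^n$, and after normalising at $B$ the map $u$ changes distances in $B$ by at most $\e$. We use two known facts.

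\begin{enumerate}
\item[(F1)] Along a noncollapsed convergent sequence with a lower Ricci bound, volumes converge, and uniformly bounded harmonic functions subconverge to harmonic functions, locally uniformly and locally strongly in $H^1$. Every harmonic function on a ball in the limit arises in this way on any smaller concentric ball \cite{Co,CC2,AH}.
\item[(F2)] Suppose $\kappa_i\to0$, $(M_i,p_i)\to(\R^n,0)$, and harmonic maps $u_i$ on $B(p_i,4R)$ converge uniformly to an isometry. Then $u_i$ is an $\e_i$-chart on $B(p_i,R)$, with $\e_i\to0$. This is the transformation theorem of \cite[Section 7]{CJN} for $n$-splitting maps, together with \cite{CC1,Co}.
\end{enumerate}

For small $\e$, an $\e$-chart is a diffeomorphism onto its image on $\frac12\Omega$, as we recall in Section \ref{chart_sect}. We use it to identify functions on $M$ and on $\R^n$. Lebesgue measure is $dx=\sqrt{\det A}\,d\vol$, and integrals are against $d\vol$ unless marked otherwise. The metric in these coordinates is $A^{-1}$, so its linearised curvature is
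$$\Rm^0_{ijkl}=\tfrac12\big(\partial_i\partial_kH_{jl}+\partial_j\partial_lH_{ik}-\partial_i\partial_lH_{jk}-\partial_j\partial_kH_{il}\big).$$
For a linear functional $\ell$ on algebraic curvature tensors, such as $\ell=\Sc$, put
$$\Phi_\ell(\psi)=\int\psi\,\ell(\Rm^0)\,dx,$$
and let $\ell^*(\Rm)$ be the maximum of $\ell(\Rm)$ over all orthonormal frames. Estimates involving $\ell$ may depend on its norm.

Theorems \ref{lsc} and \ref{regular} both rest on the following.

\begin{prop}\label{block}
Suppose $u_i$ are $\e_i$-charts on $B(p_i,L^3)$, normalised at $B(p_i,1)$, with $\e_i\to0$ and $m(p_i,2)\leq\beta_i\to0$. Suppose $\beta_i^{-1/2}H_i\to h$ as distributions on the unit ball of $\R^n$, and let $\varphi\geq0$ be smooth with compact support in that ball. Then:
\begin{enumerate}
\item $\int\varphi\,\Sc=\Phi_\Sc(\varphi)+\beta_i\big(E(h,\varphi)+o(1)\big)$, where $E(h,\varphi)$ depends only on $h$ and $\varphi$, and $E(0,\varphi)=0$.
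\item If $h=0$, then for every $\ell$ there are functions $0\leq\omega_i\leq1+o(1)$, tending to $1$ in measure, with $\Phi_\ell(\varphi)\leq\int\varphi\,\omega_i\,\ell^*(\Rm)+o(\beta_i)$.
\end{enumerate}
\end{prop}

The limit $h$ always exists along a subsequence, by the Poincar\'e inequality and $|\nabla A|^2\lesssim\tr b$. The proof occupies the next three sections.

\section{Estimates within a chart}\label{chart_sect}

From now on $u$ is an $\e$-chart on $\Omega$ with $\e$ small, and all balls lie so deep inside $\Omega$ that the dilates we use do too. We freely use the Sobolev--Poincar\'e, mean value and Cheng--Yau inequalities \cite{Li}. We also use the standard truncation estimates, which need only the Sobolev inequality: if $w\in H^1_0(B(x,1))$ and $\Delta w$ is a measure of total variation $\sigma$, then
\begin{equation}\label{pot}
\|w\|_{W^{1,1}}\lesssim\sigma,\qquad\int_{\{|w|\leq t\}}|\nabla w|^2\leq t\sigma.
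\end{equation}

Normalise at $B$. Integrating $b$ against a Cheeger--Colding cut-off \cite{CC1}, and applying the mean value inequality to $H(\xi,\xi)_+$ for unit vectors $\xi$, gives
\begin{equation}\label{basic}
\theta(B)\lesssim\fint_{2B}|H|+\kappa\lesssim a(2B),\qquad A\leq(1+C\e)A_B\quad\text{on }B.
\end{equation}
If $B'\subset B$ has radius $s$, and $s^{-n}\e$ is small, then $|A_{B'}-I|+a(B')\lesssim s^{-n}a(B)$. Thus the normalisations at nearby balls of comparable size almost agree, and we pass between them without comment. Iterating,
\begin{equation}\label{slow}
A_{B(x,s)}\geq c\,(s/r)^{C\e}A_{B(x,r)}\qquad\text{for }s\leq r.
\end{equation}
This rules out $\nabla(\xi\cdot u)(x)=0$ for $\xi\neq0$, so $du$ is invertible. Normalising at $B(x,2d(x,y))$ shows that $u(x)\neq u(y)$ for nearby $x\neq y$, and for distant points we normalise at $\Omega$.

Let $\mathfrak h^2=\sum(A^{-1})_{jk}\langle\nabla^2u^j,\nabla^2u^k\rangle$, which is unchanged by linear changes of $u$. Let $\mu=(\Sc+2n\kappa)\,d\vol$. Then
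\begin{equation}\label{mu}
|\Sc|\,d\vol\leq\mu\leq\tr(A^{-1}b)\,d\vol.
\end{equation}

\begin{lma}\label{errors}
Normalise at $B$, and write $\hat a=a(4B)$ and $\lambda=\lambda(A)$. Then
$$\int_B|H|^2+\int_B|H||\nabla^2u|\lambda^{-1}\leq\Psi\hat a,\qquad\int_B\mathfrak h\lesssim\int_B|\nabla^2u|\lambda^{-1}\lesssim\hat a.$$
In particular, for Lipschitz $\psi$ supported in $B$,
\begin{equation}\label{crude}
\Big|\int\psi\,\partial_i\partial_jA\,dx\Big|\lesssim\|\nabla\psi\|_\infty\,\hat a.
\end{equation}
\end{lma}

\begin{proof}
By \eqref{basic}, $\int_{2B}(|\Delta A|+|\nabla^2u|^2)\lesssim\hat a$. Write $H$ as a harmonic function plus an element of $H^1_0(2B)$. Then \eqref{pot} and the gradient estimate give $\int_B|\nabla A|\lesssim\hat a$. Since $H$ is bounded, the Sobolev--Poincar\'e inequality gives $\int_B|H|^2\lesssim\hat a^{n/(n-1)}$.

For small $s$, the Poincar\'e inequality gives $\int_B|A(y)-A_{B(y,s)}|^2\lesssim s^2\hat a$, while $A_{B(y,s)}\geq cs^{1/10}I$ by \eqref{slow}. Hence $\vol(B\cap\{\lambda<t\})\lesssim t^{18}\hat a$ for small $t$, and $\int_B|H|^2\lambda^{-4}\lesssim\hat a$. By H\"older's inequality,
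$$\int_B|H||\nabla^2u|\lambda^{-1}\leq\Big(\int_B|\nabla^2u|^2\Big)^{\frac12}\Big(\int_B|H|^2\Big)^{\frac14}\Big(\int_B|H|^2\lambda^{-4}\Big)^{\frac14}\leq\Psi\hat a.$$
The second estimate follows, because $|\nabla^2u|\lesssim|\nabla A|$ where $|H|\leq\frac12$, by the formula for the Christoffel symbols. For \eqref{crude}, integrate by parts once and use $|\partial_i|\leq\lambda^{-1/2}$.
\end{proof}

The next lemma contains the linearised Bianchi identity.

\begin{lma}\label{bianchi}
In the same setting, let $Y$ be a smooth vector field and $\varphi$ a smooth function, both supported in $\{|x|\leq\frac12\}\subset\R^n$. Then
$$\Big|\int\big\langle b-\tfrac12(\tr b)I,DY\big\rangle\Big|\leq\Psi\hat a\|Y\|_{C^3},\qquad\Big|\Phi_\Sc(\varphi)-\tfrac12\int\varphi\tr b\Big|\leq\Psi\hat a\|\varphi\|_{C^2}.$$
\end{lma}

\begin{proof}
We work modulo multiples of $\int_B|H|^2+\kappa\leq\Psi\hat a$. Harmonicity gives $\int\langle A,DY\rangle=0$, and $\int\sqrt{\det A}\,\tr DY=0$ by changing variables. Subtracting,
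$$\int\big\langle H-\tfrac12(\tr H)I,DY\big\rangle\equiv0.$$
Since $\Delta\varphi=\langle A,D^2\varphi\rangle$, we also have $\int\varphi\,b\equiv\int H\Delta_0\varphi$, where $\Delta_0$ is the Euclidean Laplacian. The first claim follows by using $\Delta_0Y$ in the display. The second follows by using $Y=D\varphi$, since $\Phi_\Sc(\varphi)=\int(\tr H\,\Delta_0\varphi-\langle H,D^2\varphi\rangle)\,dx$.
\end{proof}

Call a ball \emph{good} if $\theta(B)\geq c_0\,a(LB)$, where $c_0=c_0(n)$ is fixed in the next proof. For a good ball, $a(tB)$ and $\theta(tB)$ are $\lesssim\theta(B)$ for $1\leq t\leq L/2$. After normalising at $B$, define
$$\theta'(B)=\min_{|e|=1}\int_B\big(\tr b-b(e,e)\big).$$
Put $r_k=2^{-k}$. When $y$ is fixed we write $a_k=a(y,r_k)$, and similarly $\theta_k$ and $\theta'_k$, and we call $k$ good if $B(y,r_k)$ is.

\begin{lma}\label{scales}
\begin{enumerate}
\item Given $K$, if $\e$ is small then $a(z,s)\lesssim a(x,r)$ whenever $d(z,x)\leq r/100$ and $r/K\leq s\leq r/100$. The implicit constant does not depend on $K$.
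\item For every finite interval $I$ of integers,
$$\sum_{k\in I}a_k\lesssim\sum_{k\in I\ \mathrm{good}}\theta_k+\e\qquad\text{and}\qquad\sum_{k\in I}a_k\lesssim\sum_{k\in I}\theta_k'+\e.$$
\end{enumerate}
\end{lma}

\begin{proof}
Normalise at $B(y,r)$ and split off the harmonic part of $H$ on this ball. The remainder has $L^1$ norm $\lesssim\theta(y,r)$. The harmonic part oscillates by $\lesssim(a(y,r)+\theta(y,r))/K_0$ on the ball $K_0$ times smaller. So for a suitable power of two $K_0=K_0(n)$,
\begin{equation}\label{decay}
a(y,r/K_0)\leq\tfrac12a(y,r)+C\theta(y,r).
\end{equation}

For (1), normalise at $B(z,r/8)$. In Lemma \ref{bianchi} take $Y=(s^2+|x|^2)^{1-n/2}x$, cut off outside $\{|x|\leq\frac14\}$. On that set, because $b\geq0$,
$$\big\langle\tfrac12(\tr b)I-b,DY\big\rangle\geq\tfrac{n-2}2\,s^2(s^2+|x|^2)^{-n/2}\tr b,$$
and elsewhere $|DY|\lesssim1$. Thus $\theta(z,s)\lesssim(1+C(s)\Psi)\,a(x,r)$. Iterating \eqref{decay} gives (1).

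Shifting the index by a bounded amount changes any of our sums by $O(\e)$. So \eqref{decay} gives $\sum_Ia_k\leq C_1\sum_I\theta_k+C\e$. The first part of (2) follows with $c_0=1/(2C_1)$.

For the second part, normalise at $B(y,r)$, let $e$ attain $\theta'$, and put $O=2e\otimes e-I$. Since $b\geq0$,
$$\big|b-\tfrac12(\tr b)I-\tfrac12(\tr b)O\big|\lesssim\big(\tr b\,(\tr b-b(e,e))\big)^{1/2}.$$
Let $\varphi$ be a radial cut-off, equal to $1$ on $\{|x|\leq\frac14\}$ and supported in $\{|x|\leq\frac12\}$. For a power of two $K_1$, let $Y_0$ be the compactly supported radial field with divergence $\varphi(K_1x)-K_1^{-n}\varphi(x)$. Taking $Y=OY_0$ in Lemma \ref{bianchi} and using Young's inequality, we find
$$\theta(y,r/8K_1)\leq CK_1^{-2}a(y,4r)+C(K_1)\,\theta'(y,r).$$
Choose $K_1$ with $C_1CK_1^{-2}\leq\frac12$, and sum.
\end{proof}

\section{Only two directions degenerate}\label{two_sect}

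A \emph{packing in $B$} is a finite family $\cP$ of good balls, with centres in $\overline B$ and radii at most that of $B$, whose triples are disjoint. Its \emph{mass} is $m(\cP)=\sum_{B'\in\cP}m(B')$. By Vitali's lemma, from any finite family of good balls we can select some with disjoint triples, so that each original ball lies in $9B'$ for a selected $B'$ of at least the same radius. We say that $B$ satisfies $(P_\Lambda)$ if
$$\mu(B)+m(\cP)\leq\Lambda\,m(2B)\qquad\text{for every packing }\cP\text{ in }B.$$
We will prove this in Proposition \ref{packing}, by induction on the radius. In this section we fix $\Lambda\geq1$, normalise at a ball $B_0=B(p,1)$, and \emph{assume $(P_\Lambda)$ for all balls of radius at most $1$ centred in $3B_0$}.

To measure degeneration at a point $y$, let $G_k$ be the Dirichlet Green's function of $B(y,r_k)$ with pole $y$. For harmonic $f$ put
$$q_k(f)=|\nabla f|^2(y)+\int G_k\,b_f.$$
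This is a nonnegative quadratic form in $f$. We also regard it as a form on $\R^n$, by taking $f=\xi\cdot u$. Since $G_k$ is comparable to $r_k^{2-n}$ on $\partial B(y,r_{k+1})$, the maximum principle gives
\begin{equation}\label{increment}
r_k^{2-n}\int_{B(y,r_{k+1})}b_f\lesssim q_k(f)-q_{k+1}(f)\lesssim r_k^{2-n}\int_{B(y,r_k)}b_f.
\end{equation}
Up to the term in $\kappa$, the number $q_k(f)$ is the value at $y$ of the harmonic replacement of $|\nabla f|^2$ on $B(y,r_k)$. Hence
\begin{equation}\label{qA}
q_k(f)\lesssim\sup_{B(y,r_k)}|\nabla f|^2,\qquad(1-C\e)A_{B(y,r_k)}\leq q_k\leq(1+C\e)A_{B(y,r_k)}.
\end{equation}

\begin{prop}\label{key}
Suppose $\delta\in(0,1)$, and $\e$ is small depending on $\delta$ and $\Lambda$. From any packing in $B_0$ we can remove balls of total mass at most $\delta\,m(2B_0)$ so that the following holds. For each remaining ball $B(y,\rho)$ there is an $(n-2)$-plane $V\subset\R^n$ on which $q_k\geq(1-\delta)q_0$ whenever $\rho\leq r_k\leq1$.
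\end{prop}

We need four lemmas. The first says that $\tau_y(k)=\sum_{0\leq j<k}a(y,r_j)$ measures the amount of degeneration, and that at least two directions take part in it.

\begin{lma}\label{clock}
Let $j\leq k$ and $T=\tau_y(k)-\tau_y(j)$. Then $q_k\geq(1-CT-C\e)q_j$ on $\R^n$, and $q_k\leq(1-c\min\{T,1\}+C\e)q_j$ on some $2$-plane.
\end{lma}

\begin{proof}
The first claim follows from \eqref{increment}, \eqref{qA} and \eqref{basic}. For the second, by decreasing $k$ we may assume that $q_k\geq q_j/2$. By \eqref{increment} and Lemma \ref{scales}(2), the $q_j$-trace of $q_j-q_k$ on any hyperplane is at least $c\sum_{j<l\leq k}\theta'_l\geq cT-C\e$. This bounds the second largest eigenvalue from below.
\end{proof}

\begin{lma}\label{project}
Let $f$ be harmonic on $B(y,r)$, and define $\xi(f)\in\R^n$ by $\nabla(f-\xi(f)\cdot u)(y)=0$. Then for $s\leq r$,
$$\sup_{B(y,s)}|\nabla(f-\xi(f)\cdot u)|\lesssim(s/r)^{1/2}\sup_{B(y,r)}|\nabla f|.$$
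\end{lma}

\begin{proof}
Assume $\sup|\nabla f|=1$. By (F1), after normalising, $f$ is $\Psi$-close to a Euclidean harmonic function. By Taylor's theorem and the gradient estimate, for some $K=K(n)$ there is $\xi_1$ with $|\nabla(f-\xi_1\cdot u)|\leq K^{-1/2}$ on $B(y,r/K)$. Iterating, we find $\xi_j$ with error $K^{-j/2}$ on $B(y,rK^{-j})$. By \eqref{basic} and \eqref{slow}, for $l\leq j$,
$$|\nabla((\xi_{j+1}-\xi_j)\cdot u)|\lesssim K^{-j/2+C\e(j-l)}\quad\text{on }B(y,rK^{-l}).$$
Since $\xi_j\to\xi(f)$, summing over $j\geq l$ gives the result.
\end{proof}

Let $\mathcal V(x,r)=r^{-n}\vol B(x,r)$ and $\pi(x,r)=|\mathcal V(x,16r)-\mathcal V(x,32r)|+\kappa r^2$. By Bishop--Gromov,
\begin{equation}\label{pinch}
\sum_{k\geq0}\pi(x,r_k)\lesssim\e.
\end{equation}

\begin{lma}\label{conefn}
There is a function $h_x$ on $B(x,16r)$ with $\Delta h_x=2n$, such that $|h_x-d_x^2|\leq\Psi r^2$ on $B(x,14r)$, and
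$$\fint_{B(x,14r)}\Big(|\nabla^2h_x-2g|^2+(\Ric+2\kappa g)(\nabla h_x,\nabla h_x)\Big)\lesssim\pi(x,r).$$
\end{lma}

\begin{proof}
Take $r=1$, give $h_x$ the boundary values of $d_x^2$, and let $w=d_x^2-h_x$. The measure $-\Delta w=2n-\Delta d_x^2$ is at least $-C\kappa$ by Laplacian comparison. For almost every $s$, the measure $2n-\Delta d_x^2$ gives $B(x,s)$ the mass $-2s^{n+1}\partial_s\mathcal V(x,s)$. Averaging over $s\in(16,32)$ shows that $\Delta w$ has total variation $\lesssim\pi(x,1)$. So $\|w\|_{W^{1,1}}\lesssim\pi(x,1)$ by \eqref{pot}.

On $B(x,15)$ we have $|\nabla w|\lesssim1$ by the gradient estimate. Thus $w$ is uniformly small on $B(x,14)$, and
$$|\nabla h_x|^2-4h_x=4w-2\langle\nabla d_x^2,\nabla w\rangle+|\nabla w|^2$$
has $L^1$ norm $\lesssim\pi(x,1)$ on $B(x,15)$. Its Laplacian is $2|\nabla^2h_x-2g|^2+2\Ric(\nabla h_x,\nabla h_x)$, and we integrate against a cut-off.
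\end{proof}

The last lemma is a version of the avalanche principle of Goldstein--Schlag \cite{GS}.

\begin{lma}\label{avalanche}
Let $Q_0\geq\dots\geq Q_N>0$ be quadratic forms on $\R^n$, with $N\geq2$, and let $\gamma\in(0,1)$. Suppose that for each $l<N$ we have $Q_{l+1}\leq(1-\gamma)Q_l$ on some $2$-plane, and for each $l\leq N-2$ we have $Q_{l+2}\geq(1-P_l)Q_l$ on some $(n-2)$-plane. Then $Q_N\geq(1-C(\gamma)\sum P_l)Q_0$ on some $(n-2)$-plane.
\end{lma}

\begin{proof}
Here constants depend on $\gamma$, and we may assume $\sum P_l$ is small. Let $T_l$ be the identity map of $\bigwedge^{n-2}\R^n$, from the norm induced by $Q_l$ to that induced by $Q_{l+1}$. Then $\|T_l\|\leq1$, the second singular value of $T_l$ is at most $\sqrt{1-\gamma}$, and $\|T_{l+1}T_l\|\geq1-CP_l$.

Choose unit vectors with $T_l\xi_l=\|T_l\|\eta_{l+1}$. If the unit vector $\zeta$ attains $\|T_{l+1}T_l\|$, then $T_l\zeta$ is within $C\sqrt{P_l}$ of both $\pm\eta_{l+1}$ and $\pm\xi_{l+1}$. Choosing signs successively, we get $|\eta_{l+1}-\xi_{l+1}|\lesssim\sqrt{P_l}$.

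Write $T_{l-1}\cdots T_0\xi_0=x_l\xi_l+y_l$ with $y_l\perp\xi_l$. Since $T_ly_l\perp\eta_{l+1}$,
$$|y_{l+1}|\leq\sqrt{1-\gamma}\,|y_l|+C\sqrt{P_l},\qquad x_{l+1}\geq x_l-CP_l-C\sqrt{P_l}\,|y_l|.$$
Hence $\sum|y_l|^2\lesssim\sum P_l$, and $\|T_{N-1}\cdots T_0\|\geq\|T_{N-1}\|\,x_{N-1}\geq1-C\sum P_l$. This norm is the product of the $n-2$ largest singular values of the identity $(\R^n,Q_0)\to(\R^n,Q_N)$, each of which is at most $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\nu$ give the centre $y$ of each ball $B(y,\rho(y))$ of the packing the weight $m(y,\rho(y))$. By $(P_\Lambda)$ and \eqref{basic}, for $x\in3B_0$ and $r\leq1$,
\begin{equation}\label{frostman}
\nu\{y\in B(x,r):\rho(y)\leq r\}\lesssim\Lambda r^{n-2}a(x,4r).
\end{equation}
Consequently, for every $x\in 3B_0$ and $T\geq\e$,
\begin{equation}\label{maxprin}
\sum_{j\geq0}r_j^{2-n}\,\nu\{y\in B(x,r_j):\rho(y)\leq r_j,\ \tau_y(j)\leq T\}\lesssim\Lambda T.
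\end{equation}
Indeed, if $y$ belongs to the last nonempty set, with index $k$, then $B(x,4r_j)\subset B(y,8r_j)$ for $j\leq k$, and so $\sum_{j\leq k}a(x,4r_j)\lesssim\tau_y(k)+\e$.

Fix a large $K=K(\delta,\Lambda)$, and put $\delta'=c\delta$ with $c$ small. Let $k(y)$ be the least $k\geq0$ with $r_k<K\rho(y)$.

\emph{Step 1: Thin points.} Call a centre $y$ thin if for some good $k$ with $0\leq k<k(y)$, the set
$$W(y,k)=\{y'\in B(y,9r_k):K\rho(y')\leq r_k\}$$
has $\nu$-measure at most $\frac\delta{2\Lambda}m(y,r_k)$. Apply Vitali's lemma to these balls $B(y,r_k)$. The sets $W$ of the selected balls cover all thin points, so by $(P_\Lambda)$ the thin points have measure at most $\frac\delta2m(2B_0)$. Remove them. Call a remaining centre $y$ \emph{active at $k$} if $k<k(y)$ is good and $\tau_y(k)\geq\delta'$.

\emph{Step 2: Splitting functions.} Let $z$ be active at $k$, write $r=r_k$, and let $\tilde u$ be $u$ normalised at $B(z,r)$. The points of $W(z,k)$ that $\tilde u$ sends within $1/K$ of a given affine $(n-3)$-plane are covered by $CK^{n-3}$ balls of radius $r/K$. By \eqref{frostman}, Lemma \ref{scales}(1) and goodness, they have measure $\lesssim\Lambda K^{-1}m(z,r)$. We fix $K$ so that this is less than a quarter of $\nu(W(z,k))$. In the rest of Steps 2 to 4, constants may depend on $\delta$ and $\Lambda$.

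On at least half of $W(z,k)$, the function $\pi(\cdot,r)$ is at most twice its $\nu$-average. So we can choose $x_0,\dots,x_{n-2}$ in this half, with each $\tilde u(x_j)$ at distance at least $1/K$ from the affine span of the previous ones. Define a harmonic map $f:B(z,5r)\to\R^{n-2}$ by $f^j=(h_{x_0}-h_{x_j})/2r$. Lemma \ref{conefn} gives
\begin{equation}\label{split}
\theta(z,r)\int_{B(z,2r)}b_f\lesssim\int_{B(z,9r)}\pi(\cdot,r)\,d\nu.
\end{equation}
Up to a constant, $f^j/r$ is $\Psi$-close to $(\tilde u(x_j)-\tilde u(x_0))\cdot\tilde u$. By the gradient estimate and \eqref{qA}, we have $|\nabla f|\lesssim1$ on $B(z,2r)$, and $q_k(e\cdot f)\geq c$ at every point of $B(z,r)$, for all unit $e\in\R^{n-2}$.

\emph{Step 3: These functions degenerate slowly.} For each $k$, choose a maximal $r_k$-separated set of points $z$ active at $k$, and assign each $y$ active at $k$ to one such $z$ with $d(y,z)<r_k$. Then $\theta(y,r_k)\lesssim\theta(z,r_k)$ by goodness. Also $\tau_y(k)$ and $\tau_z(k)$ are comparable, since $B(y,r_j)\subset B(z,2r_j)$ for $j\leq k$, and vice versa. Using the map $f$ belonging to $(z,k)$, set
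$$D(y,k)=\sum_jr_j^{2-n}\int_{B(y,r_j)}b_f,$$
where the sum is over $k\leq j<k(y)$ with $\tau_y(j)\leq32\tau_y(k)$. By Fubini's theorem, \eqref{maxprin} and \eqref{split},
$$\int_{\{y\text{ assigned to }z\}}\frac{\theta(y,r_k)}{\tau_y(k)}D(y,k)\,d\nu(y)\lesssim\int_{B(z,9r_k)}\pi(\cdot,r_k)\,d\nu.$$
By \eqref{pinch}, the sum of the right side over $z$ and $k$ is $\lesssim\e\,m(2B_0)$. After removing further points of measure $C\sqrt\e\,m(2B_0)$, every remaining $y$ therefore satisfies
\begin{equation}\label{cheb}
\sum_{k:\ y\text{ active at }k}\frac{\theta(y,r_k)}{\tau_y(k)}D(y,k)\leq\sqrt\e.
\end{equation}

\emph{Step 4: Joining the scales.} Fix such a $y$. If $\tau_y(k(y))\leq32\delta'$, the conclusion follows from Lemma \ref{clock}. Otherwise write $\tau_y(k(y))=2^Nt_0$ with $t_0\in[\delta',2\delta')$. For $0\leq l\leq N$, let $k_l$ be the least $k$ with $\tau_y(k)\geq2^lt_0$.

By Lemma \ref{scales}(2), the weights $\theta_k/\tau_y(k)$ of the good $k\in[k_l,k_{l+1})$ add up to at least $c$. Let $D_l$ be the least value of $D(y,k)$ among these $k$. Then $\sum D_l\lesssim\sqrt\e$ by \eqref{cheb}. Since $k_{l+2}-k_{l+1}\geq2^lt_0/\e$, the numbers
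$$P_l=D_l+2^{-(k_{l+2}-k_{l+1})/2},\qquad l\leq N-4,$$
have sum at most $\Psi$.

Take $k$ and $f$ attaining $D_l$. For unit $e$ and $k_{l+2}\leq j\leq k_{l+4}$, estimates \eqref{increment} and \eqref{qA} and Lemma \ref{project} give
$$\big|q_j(\xi(e\cdot f))-q_k(e\cdot f)\big|\lesssim P_l.$$
So the vectors $\xi(f^j)$ span an $(n-2)$-plane on which $q_{k_{l+4}}\geq(1-CP_l)q_{k_{l+2}}$. By Lemma \ref{clock}, we may apply Lemma \ref{avalanche} to $Q_l=q_{k_{l+2}}$, with $\gamma$ depending only on $\delta$. We obtain an $(n-2)$-plane on which $q_{k(y)}\geq(1-\Psi)q_{k_2}$.

By Lemma \ref{clock} and the choice of $\delta'$, we lose at most $\delta/2$ between $0$ and $k_2$. We lose $\Psi$ in the boundedly many scales between $r_{k(y)}$ and $\rho(y)$.
\end{proof}

We will use the proposition through two consequences. Write $v=(u^1,\dots,u^{n-2})$, and let $A^v$ be the corresponding block of $A$.

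\begin{lma}\label{vlemma}
Suppose $t,\delta\in(0,1)$ and $\e$ is small. If $\cP$ is a packing in $B_0$ with $\lambda(A^v_B)\leq1-t$ for all $B\in\cP$, then
$$m(\cP)\leq\delta\,m(2B_0)+C(t,\delta,\Lambda)\int_{2B_0}b_v.$$
\end{lma}

\begin{proof}
We may assume $\delta\ll t^3$. Let $B(y,\rho)$ and $V$ be as in Proposition \ref{key}, and let $k$ be the last index with $r_k\geq\rho$. The form $q_0-q_k$ is at least $t/2$ on some unit vector of $V_0=\R^{n-2}\times\{0\}$. By Lemma \ref{clock}, there is a first $k'\leq k$ with $\tau_y(k')\geq ct$, and $q_0-q_{k'}$ has two eigenvalues $\gtrsim t$.

This nonnegative form is $O(\delta)$ on $V$. If it were at most $\delta$ on $V_0$, the angle between $V$ and $V_0$ would be $O(\sqrt{\delta/t})$. Then $q_0-q_k$ would be $O(\sqrt{\delta/t})$ on $V_0$, a contradiction. So by \eqref{increment},
$$\sum_{j<k'}r_j^{2-n}\int_{B(y,r_j)}b_v\gtrsim\delta.$$
Integrate this against $\nu$ and use \eqref{maxprin}.
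\end{proof}

Call a good ball $B$ \emph{$\eta$-split} if, after normalising at $B$ and applying a suitable rotation of $\R^n$, we have $\int_{64B}b_v\leq\eta\,m(B)$.

\begin{lma}\label{cover}
Suppose $t\in(0,\frac18]$, $\eta>0$ and $\e$ is small. There is a packing $\cQ$ in $B_0$ such that
\begin{enumerate}
\item the balls $9B$, for $B\in\cQ$, cover $Z=\overline{B_0}\cap\{\lambda(A)\leq1-t\}$;
\item each $B\in\cQ$ has radius at most $\Psi$, and $1-t\leq\lambda(A_B)\leq1-t/8$;
\item $m(\cQ)\lesssim m(2B_0)$, and the balls that are not $\eta$-split have total mass at most $\eta\,m(2B_0)$.
\end{enumerate}
\end{lma}

\begin{proof}
At $y\in Z$, the numbers $\lambda(q_k)$ decrease from $1+O(\e)$ to $\lambda(A(y))$ in steps of size $O(\e)$. Let $I_1$ and $I_2$ be the intervals of $k$ on which $1-\lambda(q_k)$ lies in $[\frac t6,\frac t4]$ and $[\frac t3,\frac t2]$ respectively. By Lemmas \ref{clock} and \ref{scales}(2), on each interval the sum of $\theta_k$ over good $k$ is $\gtrsim t$.

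If $B(y,r_k)$ is $\eta$-split for some $k\in I_1$, choose that ball. Otherwise choose any good ball with $k\in I_2$. Compactness and Vitali's lemma give a packing $\cQ$ satisfying (1) and (2). The first part of (3) follows from (2) and disjointness.

Apply Proposition \ref{key} to $\cQ$ with $\delta\ll t\eta$. Suppose a ball chosen from $I_2$ is not removed, and let $V$ be its plane. By \eqref{increment},
$$\sum_{k\in I_1}r_k^{2-n}\int_{B(y,64r_k)}\tr(b|_V)\lesssim\delta.$$
Then some $k\in I_1$ gives an $\eta$-split ball, contrary to our choice.
\end{proof}

\section{The Gauss--Bonnet estimate}\label{GB_sect}

We evaluate curvature in the frame $e_1,\dots,e_n$ obtained from $\nabla u^1,\dots,\nabla u^n$ by Gram--Schmidt. Normalising only rescales this frame, and $|\nabla e_j|\lesssim\mathfrak h$. Put $J=\sqrt{\det A^v}$.

Given $\ell$, let $\bar\ell$ be its average over the signed permutations of the frame that preserve the plane spanned by $e_{n-1},e_n$. Let $\chi\in[0,1]$ be a smooth function of $H$, equal to $1$ for $|H|\leq\frac14$ and to $0$ for $|H|\geq\frac12$. Define
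$$\ell_\chi=\chi\ell+(1-\chi)\bar\ell.$$
Then $\ell_\chi(\Rm)\leq\ell^*(\Rm)$, and $\Sc_\chi=\Sc$. For a packing $\cS$, let $\zeta$ be the minimum, over $B'\in\cS$, of the piecewise linear radial functions equal to $0$ on $9B'$ and to $1$ outside $10B'$.

\begin{lma}\label{GB}
Normalise at $B$. Let $\cS$ be a packing with radii at most $1$, such that the balls $9B'$, for $B'\in\cS$, cover $B\cap\{\lambda(A^v)\leq\frac1{10}\}$. If $\psi$ is supported in $B$ and $|\psi|+|\nabla\psi|\lesssim1$, then
$$\Big|\Phi_\ell(\psi)-\int\psi\,\zeta J\,\ell_\chi(\Rm)\Big|\lesssim\int_Bb_v+m(\cS)+\Psi\,a(4B)+\Big(m(B)\int_Bb_v\Big)^{1/2}.$$
The last term can be omitted when $\ell=\Sc$.
\end{lma}

\begin{proof}
For any orthonormal frame, commuting derivatives of $e_k$ gives
\begin{equation}\label{frame}
\begin{split}
\langle R(e_i,e_j)e_k,e_l\rangle={}&\dv\big(\langle\nabla_{e_j}e_k,e_l\rangle e_i-\langle\nabla_{e_i}e_k,e_l\rangle e_j\big)\\
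&+O\big(|\nabla e_k|(|\nabla e_i|+|\nabla e_j|+|\nabla e_l|)\big),\\
\Ric(e_k,e_k)={}&\dv\big(\nabla_{e_k}e_k-(\dv e_k)e_k\big)+O(|\nabla e_k|^2).
\end{split}
\end{equation}
Work first where $\lambda(A^v)\geq\frac1{10}$. There $|\nabla J|+|\nabla e_k|\lesssim|\nabla^2v|$ for $k\leq n-2$.

By symmetry, $\bar\ell(\Rm)$ is a linear combination of
$$\sum_{j<k\leq n-2}\sec(e_j,e_k),\qquad\sum_{k\leq n-2}\Ric(e_k,e_k),\qquad\sec(e_{n-1},e_n).$$
By \eqref{frame}, $J$ times either of the first two equals $\dv(JX)+O(|\nabla^2v|^2)$, with $X$ the vector field given there. The same holds for the third, by the local form of Gauss--Bonnet on the level sets of $v$. Indeed, let $\varpi=\langle\nabla e_{n-1},e_n\rangle$, so that $X=\varpi(e_{n-1})e_n-\varpi(e_n)e_{n-1}$. The structure equation gives
$$\sec(e_{n-1},e_n)=-d\varpi(e_{n-1},e_n)+O(|\nabla^2v|^2).$$
The form $\varpi\wedge dv^1\wedge\dots\wedge dv^{n-2}$ is the contraction of the volume form with $-JX$. Differentiating it gives $-J\,d\varpi(e_{n-1},e_n)=\dv(JX)$. Altogether, $J\bar\ell(\Rm)=\dv(JX_1)+O(|\nabla^2v|^2)$ for a combination $X_1$ of these fields.

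The functional $\ell-\bar\ell$ involves only components with at least one index $k\leq n-2$. By \eqref{frame} it equals $\dv X_2+O(|\nabla^2v|\mathfrak h)$, with $|X_2|\lesssim|\nabla^2v|$. So $Y=J(X_1+\chi X_2)$ satisfies
$$\dv Y=J\ell_\chi(\Rm)+O\big(|\nabla^2v|^2+|\nabla^2v||\nabla^2u|\big)\qquad\text{where }\zeta>0,$$
and the last error is absent if $\ell=\bar\ell$.

Multiply by $\psi\zeta$ and integrate by parts. Everywhere on $B$ we have $|Y|\lesssim\mathfrak h$. For a good ball $B'$ of radius $r'$, Lemma \ref{errors} gives $\int_{10B'}\mathfrak h\lesssim r'm(B')$. Replacing $\nabla(\psi\zeta)$ by $\nabla\psi$ therefore costs $O(m(\cS))$.

It remains to compare $-\int\langle Y,\nabla\psi\rangle$ with $\Phi_\ell(\psi)$. In coordinates, $Y$ is linear in $\partial H$, with coefficients smooth in $H$. Freezing the coefficients and the volume density at $H=0$ costs $O(\int_B|H||\nabla^2u|\lambda(A)^{-1})\leq\Psi a(4B)$. The frozen field has Euclidean divergence $\ell(\Rm^0)$, as we see by linearising \eqref{frame}, which holds for all metrics.
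\end{proof}

\begin{lma}\label{splitball}
Given $t\in(0,\frac18]$ and $\Lambda$, there is $\eta>0$ such that the following holds for small $\e$. Let $B$ be $\eta$-split, normalise and rotate accordingly, and assume $(P_\Lambda)$ for balls of radius at most $20$ centred in $60B$. Then, with implicit constants independent of $t$ and $\Lambda$:
\begin{enumerate}
\item $\mu(12B)+m(\cP)\lesssim m(B)$ for every packing $\cP$ with centres in $9B$ and radii at most $1$.
\item There is a function $0\leq\omega\leq1+C\e$ such that, for all $\psi\geq0$ supported in $\overline{10B}$ with $\psi+|\nabla\psi|\lesssim1$,
$$\Big|\int\psi\,\Sc-\Phi_\Sc(\psi)\Big|\lesssim t\,m(B),\qquad\Phi_\ell(\psi)\leq\int\psi\,\omega\,\ell^*(\Rm)+Ct\,m(B).$$
\end{enumerate}
\end{lma}

\begin{proof}
By Lemma \ref{vlemma} on $20B$, we can choose $\eta\leq t^2$ so that
\begin{equation}\label{rare}
m(\cS)\leq t\,m(B)/\Lambda
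\end{equation}
for every packing $\cS$ in $20B$ whose balls all have $\lambda(A^v_{B'})\leq1-t/2$.

Let $\sigma$ be $\frac18$ or $1-t$. As in the proof of Lemma \ref{cover}, each point of $\overline{20B}\cap\{\lambda(A^v)\leq\sigma\}$ is the centre of a good ball $B'$ of radius at most $\Psi$ with $\lambda(A^v_{B'})\leq\sigma+t/2$. Select a packing $\cS$ of these whose ninefold dilates cover that set. By \eqref{rare} and $(P_\Lambda)$,
\begin{equation}\label{rare2}
\mu\{\zeta<1\}\lesssim t\,m(B).
\end{equation}

For (1) take $\sigma=\frac18$. Apply Lemma \ref{GB} on $20B$, with $\ell=\Sc$ and $\psi\geq0$ equal to $1$ on $12B$. We have $J\geq c$ where $\zeta>0$, and $\kappa\lesssim m(B)$. So \eqref{crude} and \eqref{rare2} give $\mu(12B)\lesssim m(B)$.

The balls of $\cP$ on which the average of $A^v$ has an eigenvalue at most $\frac12$ are handled by \eqref{rare}. Let $B''$ be any other ball of $\cP$. If $B'\in\cS$ and $10B'$ meets $2B''$, then $B'$ is at least ten times smaller than $B''$. Otherwise $B''\subset40B'$, and \eqref{basic} would give $\lambda(A^v_{B''})\leq\frac14$. In particular such a $B'$ is centred in $3B''$. Normalise at $B''$, and apply Lemmas \ref{bianchi} and \ref{GB} with a cut-off equal to $1$ on $B''$ and supported in $2B''$. Since $B''$ is good, the $\Psi$ terms can be absorbed, and
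$$m(B'')\lesssim\mu(2B'')+\int_{2B''}b_v+\sum_{B'\in\cS\text{ centred in }3B''}m(B').$$
The balls $3B''$ are disjoint, so summing proves (1).

For (2) take $\sigma=1-t$ and $\omega=\zeta J$. Lemma \ref{GB} gives the second claim, and gives the first with $\omega\Sc$ in place of $\Sc$. Now $J=1+O(t)$ where $\zeta>0$, so $\int_{10B}|1-\omega|\,d\mu\lesssim t\,m(B)$ by (1) and \eqref{rare2}.
\end{proof}

We can now close the induction. For a chart on $B(p,L^3)$, call $B(x,r)$ \emph{interior} if $d(p,x)+L^2r\leq L^3/2$.

\begin{prop}\label{packing}
There are $\e_0>0$ and $\Lambda$, depending only on $n$, such that $(P_\Lambda)$ holds for every interior ball of an $\e_0$-chart.
\end{prop}

\begin{proof}
On sufficiently small balls $A$ is almost constant, so $(P_\Lambda)$ holds by \eqref{mu} if $\Lambda\geq C$. Suppose it holds for interior balls of radius at most $r/2$, and let $B_0$ be interior, of radius at most $r$. A ball centred in $3B_0$ and no larger than $B_0$ is covered by boundedly many interior balls of half its radius, and a packing in it has boundedly many balls larger than those. So the assumption of Section \ref{two_sect} holds with $C\Lambda$ in place of $\Lambda$.

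Normalise at $B_0$. Take $\cQ$ from Lemma \ref{cover}, with $t=\frac18$ and with $\eta\leq1/\Lambda$ as in Lemma \ref{splitball}. Let $\cP$ be a packing in $B_0$. The $\mu$-measure of $B_0\setminus Z$, and the mass of the balls $B'\in\cP$ with $\lambda(A_{B'})\geq\frac12$, are both $\lesssim m(2B_0)$.

By \eqref{basic}, any other $B'\in\cP$ has its centre in $Z$, hence in $9B$ for some $B\in\cQ$. It is no larger than $B$, since otherwise $B\subset10B'$ and $A_B\leq(1+C\e)A_{B'}$. Each $\eta$-split $B\in\cQ$ thus accounts for at most $Cm(B)$ of what remains, by Lemma \ref{splitball}(1). Each other $B\in\cQ$ accounts for at most $C\Lambda m(B)$, by $(P_\Lambda)$ for $9B$. Therefore
$$\mu(B_0)+m(\cP)\leq C_2(1+\Lambda\eta)\,m(2B_0),$$
with $C_2$ depending only on $n$. We fix $\Lambda\geq2C_2$, then $\eta$, and then $\e_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
Fix a small $t>0$, and drop the index $i$, which is large. By Proposition \ref{packing} we may take $\cQ=\{B_1,B_2,\dots\}$ from Lemma \ref{cover}, with $\eta\leq t$ as in Lemma \ref{splitball}. Order these balls so that their radii $s_j$ decrease. Let $\chi_j$ be the radial cut-off equal to $1$ on $9B_j$ and $0$ outside $10B_j$, and set
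$$\psi_j=\chi_j\prod_{l<j}(1-\chi_l),\qquad\psi_0=1-\sum_{j\geq1}\psi_j.$$
Each point lies in boundedly many $10B_l$ of each dyadic size, so $|\nabla\psi_j|\lesssim1/s_j$. Since $\fint_{B_j}|H|\geq t/8$, we have $\sum\vol(10B_j)\lesssim\e/t$, and so $\psi_0\to1$ in measure.

If $B_j$ is not $\eta$-split, then $\mu(10B_j)+|\Phi_\ell(\varphi\psi_j)|\lesssim m(B_j)$, and these terms add up to $O(t\beta)$. If $B_j$ is $\eta$-split we use Lemma \ref{splitball}(2). Apart from scaling, the chart used there differs from ours by a matrix within $O(t)$ of a rotation. The rotation does not affect $\ell^*$ or $\Sc$, and the rest costs $O(t\,m(B_j))$ by \eqref{crude}. Summing, for some $0\leq\omega'\leq(1+C\e)(1-\psi_0)$,
\begin{equation}\label{ridges}
\begin{split}
\Phi_\Sc(\varphi(1-\psi_0))&=\int\varphi(1-\psi_0)\,\Sc+O(t\beta),\\
\Phi_\ell(\varphi(1-\psi_0))&\leq\int\varphi\,\omega'\ell^*(\Rm)+O(t\beta).
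\end{split}
\end{equation}
Here and below, constants may depend on $\varphi$.

On the support of $\varphi\psi_0$ we have $|H|\lesssim t$. There we can write
$$\ell(\Rm)\,d\vol=\Big(\sum_k\partial_k\big(U^k(H)[\partial H]\big)+W(H)[\partial H,\partial H]\Big)dx,$$
where $U$ and $W$ are universal and smooth in $H$, and $\sum_k\partial_k(U^k(0)[\partial H])=\ell(\Rm^0)$. Thus $\int\varphi\psi_0\,\ell(\Rm)-\Phi_\ell(\varphi\psi_0)$ equals
\begin{equation}\label{quad}
\int\Big(\varphi\psi_0W(H)[\partial H,\partial H]-(U(H)-U(0))[\partial H]\cdot D(\varphi\psi_0)\Big)dx.
\end{equation}
The part containing $D\psi_0$ is $O(t\,m(\cQ))=O(t\beta)$, by Lemma \ref{errors}.

Write $H=\tilde h+w$ on $B(p,2)$, with $\tilde h$ harmonic and $w\in H^1_0$. By \eqref{pot}, $\beta^{-1/2}w\to0$ in $L^1$. By (F1), $\beta^{-1/2}\tilde h$ converges to $h$ on the unit ball, uniformly and in $H^1$, with bounded gradient. The Sobolev inequality then shows that $\beta^{-1/2}H\to h$ in $L^2$. On the support of $\varphi\psi_0$ we have $|w|\lesssim t$, so the integral of $|\nabla w|^2$ over this set is $O(t\beta)$, by \eqref{pot}. Hence \eqref{quad} equals $\beta\big(E_\ell(h,\varphi)+O(\sqrt t)+o(1)\big)$, where
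$$E_\ell(h,\varphi)=\int\Big(\varphi\,W(0)[\partial h,\partial h]-\big(DU(0)h\big)[\partial h]\cdot D\varphi\Big)dx.$$
Combine this with \eqref{ridges}, take $E=E_\Sc$ and $\omega=\psi_0+\omega'$, and let $t\to0$ slowly as $i\to\infty$.
\end{proof}

\section{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{lsc}]
We may assume that the measures $F(\Rm_{g_i})\,d\vol_{g_i}$ converge weakly to a finite measure $\sigma$ on $M$. Fix $y\in M$, and choose harmonic coordinates $u$ centred at $y$ with $A=I+O(|x|^2)$. By convexity there is an affine function $\ell+c_*\leq F$, with equality at $\Rm_g(y)$. By invariance, $\ell^*\leq F-c_*$.

By (F1), $u$ is a limit of harmonic maps $u_i$ near points $y_i\to y$. Given $s_j\to0$, normalise $u_i$ at $B(y_i,s_j)$, with $i=i(j)$ growing sufficiently fast. By (F2) and \eqref{basic}, Proposition \ref{block} applies with $h=0$ and with $\beta_j$ a constant multiple of $s_j^2$. The quantity $\Phi_\ell(\varphi)$ is an integral of $H$ against derivatives of $\varphi$, so by (F1) we can also arrange that
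$$\Phi_\ell(\varphi)=s_j^2\Big(\ell(\Rm_g(y))\int\varphi\,dx+o(1)\Big).$$
Undoing the scaling in Proposition \ref{block}(2), and using $F\geq0$, we obtain
$$F(\Rm_g(y))\int\varphi\,dx\leq\liminf_{j\to\infty}s_j^{-n}\int\varphi(u/s_j)\,d\sigma.$$
So the lower density of $\sigma$ is everywhere at least $F(\Rm_g)$, and $\sigma\geq F(\Rm_g)\,d\vol_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
Let $M_i$ and $M_i'$ both converge to $X$, and rescale around a regular point. By (F1) and (F2), there are $\e_0$-charts $u_i$ and $u_i'$ on the two sequences, converging to the same map $u$. Proposition \ref{packing} and \eqref{mu} give the bound on total variation.

Pass to subsequences along which the measures $\mu_i$ and $\mu_i'$ converge weakly to $\mu$ and $\mu'$ on the unit ball, and $\tr b_i$ and $\tr b_i'$ also converge weakly. Let $\sigma$ be the sum of these four limits and $\mathcal H^n$, and write $\mu-\mu'=f\sigma$. It suffices to show that $f(y)=0$ at each regular point $y$ such that
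\begin{equation}\label{lebesgue}
\int_{B(y,s)}|f-f(y)|\,d\sigma=o\big(\sigma(B(y,5s))\big)\qquad\text{as }s\to0,
\end{equation}
since \eqref{lebesgue} holds $\sigma$-almost everywhere by Vitali's lemma.

By (F1), the quantities $A_B$ and $a(B)$ along either sequence converge to those of $u$ on $X$. The normalisations of $u$ at $B(y,s)$ subconverge, as $s\to0$, to harmonic maps of $\R^n$ with subquadratic growth, by \eqref{slow}. These maps are linear, hence orthogonal. In particular $a(y,s)\to0$.

Fix $\varphi\in[0,1]$, equal to $1$ on $\{|x|\leq\frac12\}$ and compactly supported in the unit ball. Given $s_j\to0$, let $\varphi_j$ be $\varphi$ composed with $u$ normalised at $B(y,s_j)$. Suppose that $\beta_j\to0$, and that for each $j$ we have $\theta(y_i,2s_j)\lesssim\beta_j$ for large $i$ along both sequences, where $y_i\to y$. Normalise at scale $s_j$, with $i=i(j)$ growing sufficiently fast. By (F2), Proposition \ref{block} applies to both sequences. By (F1), they have the same limit $h$ after passing to a subsequence, and the same $\Phi_\Sc(\varphi)$ up to $o(\beta_j)$. Therefore
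$$\int\varphi_jf\,d\sigma=o(s_j^{n-2}\beta_j).$$
By \eqref{lebesgue}, we will have $f(y)=0$ if we can choose $s_j$ and $\beta_j$ so that, in addition,
\begin{equation}\label{doubling}
\sigma(B(y,5s_j))\lesssim s_j^{n-2}\beta_j\lesssim\int\varphi_j\,d\sigma.
\end{equation}
Here constants may depend on $y$. Note that $\sigma(B(y,s))\lesssim s^{n-2}a(y,4s)$, by Proposition \ref{packing} and \eqref{basic}. There are two cases.

If $\sum_ka(y,r_k)<\infty$, then $A_{B(y,s)}$ has an invertible limit, and so along both sequences $\limsup_im(y_i,2s)\lesssim\sigma(B(y,5s))$. Since $\sigma\geq\mathcal H^n$, there are $s_j\to0$ with $\sigma(B(y,5s_j))\lesssim\sigma(B(y,s_j/4))$. Take $\beta_j=s_j^{2-n}\sigma(B(y,5s_j))$.

If $\sum_ka(y,r_k)=\infty$, then Lemma \ref{scales}(2) gives $s_j\to0$ such that each $B(y_i,s_j/4)$ is good in $M_i$ for infinitely many $i$. Choose $i(j)$ among these, and take $\beta_j=a(y,Ls_j/4)$. Then $h=0$, and $\Phi_\Sc(\varphi)\gtrsim\beta_j$ by Lemma \ref{bianchi}. So Proposition \ref{block}(1) gives $\int\varphi_j\,d\mu\gtrsim s_j^{n-2}\beta_j$, and \eqref{doubling} holds.

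The last assertion of the theorem follows by taking $M_i'=M$.
\end{proof}

\section{The examples}

\begin{proof}[Proof of Theorem \ref{main}]
We have seen that (2) implies (1). Suppose (2) fails, so that some element of $\cC$ has $\Ric(e,e)<0$. Let $\mathcal I$ and $\mathcal Z$ be the curvature tensors of $\mathbb S^n$ and $\mathbb S^{n-1}\times\R$. Averaging over the stabiliser of $e$ gives $s\mathcal Z-t\mathcal I\in\cC$ with $t>0$, so $s\mathcal Z$ is interior to $\cC$. If $s\leq0$, averaging over $O(n)$ would show that $0$ is interior, which is excluded. Hence $\mathcal Z-\delta\mathcal I\in\cC$ for some $\delta>0$.

The metric $dr^2/(1-\gamma(r))+r^2g_{\mathbb S^{n-1}}$, with $0<\gamma<1$, has
$$\Rm=\frac{\gamma'}{2r}\,\mathcal I+\Big(\frac\gamma{r^2}-\frac{\gamma'}{2r}\Big)\mathcal Z.$$
This lies in $\cC$ whenever $-2\delta\leq r\gamma'/\gamma\leq2$. Start from the unit sphere, $\gamma=r^2$. As $r$ decreases below any given small radius, let $r\gamma'/\gamma$ fall from $2$ to $-\delta$, and keep it there until $\gamma$ reaches $1$ at some $r_0>0$. Continue with a cylinder of radius $r_0$. As a function of arclength, $r$ is then $C^{1,1}$. The required inequalities are linear in its second derivative and hold strictly on both sides of the junction, so they survive mollification there.

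In this way we can attach any number of thin cylinders to a sphere while staying in $\cC$. Scaling down and joining cylinders, we approximate any finite connected metric graph, and hence any closed Riemannian manifold \cite{BBI}. Some closed $n$-manifold has $\Rm\notin\cC$ at a point, so (1) fails.
\end{proof}

The final example reverses the construction of \cite{LT2}: the ridge is stretched rather than shortened.

\begin{proof}[Proof of Theorem \ref{cone}]
By taking products we may assume $n=3$. Fix a cut-off $\chi(r)\in[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\delta>0$ put
$$\alpha(r)=\Theta^2+\delta\,\chi(r)\log\frac{1+s^2}{r^2+s^2},$$
with $s>0$ chosen so that $\alpha(0)=1$. On $[0,1]$ we have $\alpha'\leq0$ and $(r\alpha')'\leq0$. As $\delta\to0$, we have $\Theta^2-C\delta\leq\alpha\leq1$, and $\alpha\to\Theta^2$ in $C^2$ away from $r=0$. In cylindrical coordinates, consider the smooth metrics
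$$g=\frac{dr^2}{\alpha}+r^2d\vartheta^2+dz^2,\qquad\tilde g=\frac{dr^2}{\alpha}+r^2d\vartheta^2+\frac{\alpha}{\Theta^2}\,dz^2.$$
Both converge smoothly to the metric of $X$ away from the axis. The distances of the product $g$ converge to that of $X$. The same holds for $\tilde g$: the lower bound follows from $\tilde g\geq(1-o(1))g$, and the upper bound by using curves that avoid the axis.

The surface factor of $g$ has Gauss curvature $-\alpha'/2r\geq-o(1)$. By Gauss--Bonnet, $\int\Sc(g)\,d\vol_g=4\pi(1-\Theta)$ per unit of $z$.

The eigenvalues of the Ricci tensor of $\tilde g$ are $-\alpha'/r$ in the $\vartheta$ direction, and $-(r\alpha')'/2r$ in the $r$ and $z$ directions. So $\Ric_{\tilde g}\geq-o(1)$. Per unit of $z$,
$$\int\Sc(\tilde g)\,d\vol_{\tilde g}=\frac{2\pi}\Theta\int_0^\infty\big(-\alpha'-(r\alpha')'\big)\,dr=\frac{2\pi(1-\Theta^2)}\Theta.$$
In both cases the scalar curvature is bounded below, vanishes for $r\geq2$, and tends to zero away from the axis. Letting $\delta\to0$ gives the two stated limits.
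\end{proof}

\end{document}
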